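\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\val}{\operatorname{val}}

\title{Every Poset Tournament Is a Rebel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine which tournaments $H$ have the property that all $H$-free tournaments have bounded domination number. Chudnovsky, Kim, Liu, Seymour and Thomass\'e called such tournaments rebels, showed that every rebel is a poset tournament, and conjectured the converse. We prove their conjecture. It follows that every tournament of sufficiently large domination number has a subtournament of bounded size and large domination number, which answers a question of Harutyunyan, Le, Thomass\'e and Wu.

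The proof resembles the scheme behind near-feasible stable matchings. A fixed point theorem gives a fractional solution whose whole support satisfies the hard constraints, and we round it iteratively inside its support.

The results extend beyond tournaments: a hereditary class of oriented graphs has bounded domination number if and only if it omits an edgeless graph and a poset tournament.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Related Work}

Tournaments are the basic model of pairwise comparison in voting, ranking and competition. An alternative that beats all the others rarely exists, so one often settles for a small \emph{dominating set}: a set of alternatives such that every outsider loses to one of them. Random tournaments show that no constant size is enough in general. It is therefore natural to ask which local structures are responsible when every dominating set is large.

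This question was studied by \citet{cklst}. They call a tournament $H$ a \emph{rebel} if the tournaments with no copy of $H$ have bounded domination number. Using VC-dimension, they proved that $H$ is a rebel whenever its vertices can be split into two transitive sets, and by a longer argument they found a rebel that cannot be split in this way. In the other direction, they disproved Wu's conjecture that all tournaments are rebels. They showed that every rebel is a \emph{poset tournament}, meaning that in some ordering of its vertices the backward arcs form a transitive relation. They conjectured that this necessary condition is also sufficient.

A related question is whether a large domination number has a small witness. \citet{hltw} proved that a tournament of sufficiently large domination number contains a subtournament of bounded size and large \emph{chromatic} number. They asked whether one can find a subtournament of bounded size and large \emph{domination} number, which is a stronger conclusion. Both problems are discussed by \citet{nss}, together with the question of whether a large domination number forces a subtournament whose reverse has large domination number. To the best of our knowledge, all three have remained open.

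Bounded domination is known for several particular classes. These include majority tournaments with a bounded number of voters \citep{abkkw}, unions of a bounded number of partial orders \citep{blt}, and tournaments of bounded fractional chromatic number \citep{bct}. Beyond tournaments, it holds for oriented graphs with bounded independence number and no directed triangle \citep{hlnt}.

Our method has a parallel in stable matching. \citet{csaji}, building on \citet{nv}, treats markets with no stable solution in two steps. First, Scarf's lemma \citep{scarf} provides a fractional stable solution. Second, this solution is rounded iteratively. The key observation is that stability is certified by the support, so it survives rounding inside the support once the capacities are adjusted. Our proof has two similar steps and a similar observation. The tools differ: we use Brouwer's theorem, the continuous counterpart of Scarf's lemma, and we round by sampling rather than by deleting rows of a linear program.

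Fixed points have been applied to domination before. \citet{ah} obtained fractional kernels from Scarf's lemma. \citet{snl} rounded an equilibrium to a Condorcet winning set of size five; see also \citet{crw}. The work closest to ours is that of \citet{cn}. Among other results, they give a fixed point proof of the theorem of \citet{blt}, which works with a vertex left undominated by a tuple of random samples. We use a conditional version of that idea. It has one distribution for each possible history of the construction, and this allows us to control the arc between two vertices that were chosen to beat overlapping sets.

\subsection{Contributions}

We settle the three problems above, and we extend the answer to oriented graphs.

\begin{itemize}
\item \emph{Rebels:} Every poset tournament is a rebel (Theorem~\ref{thm:rebel}). If it has $h$ vertices, then our bound on the domination number is a fourfold exponential in $O(h)$.

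\item \emph{Small witnesses:} For every $k$ there is one fixed tournament of domination number greater than $k$ that appears, as does its reverse, in every tournament of sufficiently large domination number (Theorem~\ref{thm:local}).

\item \emph{Oriented graphs:} An oriented graph of sufficiently large domination number contains a large independent set or any prescribed poset tournament (Theorem~\ref{thm:oriented}). This characterizes the hereditary classes of oriented graphs with bounded domination number (Corollary~\ref{cor:classes}).
\end{itemize}

The only outside result needed for the first two items is Brouwer's theorem. The third also uses the Ramsey theorem for ordered posets.

\section{Preliminaries}

We write $[k]=\{1,\dots,k\}$. All graphs and posets are finite. For a probability distribution $\sigma$ on a finite set $V$ and a function $g:V\to\mathbb{R}$, we write $\sigma(g)=\Ex_{v\sim\sigma}\,g(v)$.

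\medskip
\textbf{Oriented Graphs and Domination.}
An \emph{oriented graph} $D$ on a vertex set $V$ is a directed graph with no loops and at most one arc between any two vertices. We write $u\to v$ if there is an arc from $u$ to $v$, and $u\not\to v$ otherwise. A \emph{tournament} is an oriented graph in which any two distinct vertices are adjacent. Its \emph{reverse} is obtained by reversing all arcs. A class of oriented graphs is \emph{hereditary} if it is closed under isomorphism and induced subgraphs.

\begin{definition}
A vertex $v$ \emph{blocks} a set $S\subseteq V$ if $v\notin S$ and $s\not\to v$ for all $s\in S$. A set is \emph{dominating} if no vertex blocks it. The \emph{domination number} $\gamma(D)$ is the smallest size of a dominating set.
\end{definition}

A vertex that blocks $S$ also blocks every subset of $S$.

\subsection{Poset Tournaments}

An \emph{ordered poset} $P$ on $[h]$ is a strict partial order $\prec$ on $[h]$ such that $i\prec j$ implies $i<j$. We let $E(P)$ be the set of pairs $(i,j)$ with $i<j$ and $i\not\prec j$. These are the incomparable pairs.

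\begin{definition}
The tournament $H(P)$ has vertex set $[h]$, an arc $j\to i$ whenever $i\prec j$, and an arc $i\to j$ whenever $(i,j)\in E(P)$. A \emph{poset tournament} is a tournament isomorphic to some $H(P)$.
\end{definition}

Subtournaments of poset tournaments are poset tournaments. So are their reverses, as one sees by reversing both $<$ and $\prec$. It is convenient to look first for a relaxed copy of $H(P)$.

\begin{definition}\label{def:weak}
A \emph{weak copy} of $P$ in an oriented graph is a sequence of vertices $v_1,\dots,v_h$, not necessarily distinct, such that
\begin{enumerate}
\item if $i\prec j$, then $v_i\ne v_j$ and $v_i\not\to v_j$;
\item if $(i,j)\in E(P)$, then $v_j\not\to v_i$.
\end{enumerate}
\end{definition}

\subsection{Cubes and Weak Regularity}

The three lemmas of this subsection are standard. We include their short proofs in the form that we need.

A \emph{$d$-cube} in $2^{[N]}$ is a map $\psi:2^{[d]}\to 2^{[N]}$ of the form $\psi(I)=X_0\cup\bigcup_{i\in I}X_i$, where $X_0,\dots,X_d$ are disjoint and $X_1,\dots,X_d$ are nonempty. Such a map is injective and satisfies $\psi(I\cap J)=\psi(I)\cap\psi(J)$. There are at most $(d+2)^N$ of them. The next lemma is a simple case of the theorem of \citet{hj}.

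\begin{lemma}\label{lem:cube}
If $N\ge\sum_{t=0}^{d-1}q^{3^t}$, then every colouring of $2^{[N]}$ with $q$ colours is constant on the image of some $d$-cube.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Let $N'=N-q$ and $B_s=\{N'+1,\dots,N'+s\}$ for $0\le s\le q$. For each $A\subseteq[N']$ there are $s<t$ such that $A\cup B_s$ and $A\cup B_t$ have the same colour. Label $A$ by $s$, $t$ and this colour. There are at most $q^3$ labels, so the label is constant on some $(d-1)$-cube in $2^{[N']}$. Add $B_s$ to its set $X_0$, and put $X_d=B_t\setminus B_s$.
\end{proof}

For distributions $\sigma,\tau$ on $V$ and a function $F:V^2\to[-1,1]$, define
\begin{align*}
\|F\|_{\sigma,\tau}&=\max_{f,g:V\to[-1,1]}\big|\Ex\, f(u)g(v)F(u,v)\big|,\\
\Box_{\sigma,\tau}(F)&=\Ex\, F(u,v)F(u,v')F(u',v)F(u',v'),
\end{align*}
where $u,u'\sim\sigma$ and $v,v'\sim\tau$ are independent.

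\begin{lemma}\label{lem:box}
$\|F\|_{\sigma,\tau}^4\le\Box_{\sigma,\tau}(F)\le\|F\|_{\sigma,\tau}$.
\end{lemma}
\begin{proof}
Two applications of the Cauchy--Schwarz inequality give
\[
|\Ex\, f(u)g(v)F(u,v)|^4\le\big(\Ex_{v,v'}\,g(v)g(v')\,\Ex_u F(u,v)F(u,v')\big)^2\le\Box_{\sigma,\tau}(F).
\]
For the upper bound, fix $u'$ and $v'$, and take $f=F(\cdot,v')$ and $g=F(u',\cdot)$.
\end{proof}

Call $w:V^2\to[0,1]$ \emph{balanced} if $w(u,v)+w(v,u)=1$ for all $u,v\in V$. The following is a form of the weak regularity lemma of \citet{fk}.

\begin{lemma}\label{lem:reg}
Let $w$ be balanced, let $\lambda$ be a distribution on $V$, and let $\varepsilon>0$. There are a partition of $V$ into at most $4^{\lceil\varepsilon^{-2}\rceil}$ classes and a balanced function $W$, constant on each product of two classes, such that $\|w-W\|_{\lambda,\lambda}\le\varepsilon$.
\end{lemma}
\begin{proof}
Given a partition, define $W$ on each product of two classes as the average of $w$ under $\lambda\times\lambda$, or as $1/2$ if the product has measure zero. Then $W$ is balanced. Start with the trivial partition. If $\|w-W\|_{\lambda,\lambda}>\varepsilon$, then by bilinearity this is witnessed by some $f,g:V\to\{-1,1\}$. Split each class into at most four according to the values of $f$ and $g$, and let $W'$ be the new function. Then
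\[
\varepsilon^2<\big(\Ex\, f(u)g(v)(W'-W)(u,v)\big)^2\le\Ex (W'-W)^2=\Ex\, W'^2-\Ex\, W^2 .
\]
Since $0\le \Ex\, W^2\le1$, this can happen at most $\varepsilon^{-2}$ times.
\end{proof}

\subsection{Brouwer's Theorem}

Our fractional solution comes from the following classical result.

\begin{lemma}[Brouwer]\label{lem:brouwer}
Every continuous map from a nonempty compact convex subset of $\mathbb{R}^m$ to itself has a fixed point.
\end{lemma}

\section{Poset Tournaments Are Rebels}\label{sec:main}

Let $P$ be an ordered poset on $[h]$, and write $E=E(P)$. Our purpose is to find a weak copy of $P$ in every oriented graph of sufficiently large domination number.

Condition (1) of Definition~\ref{def:weak} can be met by choosing each $v_j$ to block the vertices below it. The difficulty is condition (2), since later vertices might always beat earlier ones. The fixed point will make early and late vertices statistically alike, which rules this out.

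\subsection{Preparations}

We choose the following constants, in this order. They depend only on $h$.
\begin{gather*}
n=2^h,\qquad q=2^{n^2},\qquad N=\sum_{t=0}^{h-1}q^{3^t},\qquad r=2^N,\qquad c=4^{-h^2}(h+2)^{-N},\\
\varepsilon=\Big(\frac{c}{4h^2}\Big)^4,\qquad M=4^{\lceil\varepsilon^{-2}\rceil},\qquad b=\Big\lceil\frac{8hM^h}{\varepsilon}\Big\rceil^2,\qquad \eta=b^{-1/2},\\
L=rb,\qquad K=K(h)=brL^r.
\end{gather*}
Here $N$ is at most doubly exponential in $O(h)$, the numbers $r$ and $1/\varepsilon$ are at most triply exponential, and $M$, $b$, $L$ and $K$ are at most fourfold exponential.

Let $D$ be an oriented graph on $V$ with $\gamma(D)>K$. For each $S\subseteq V$ with $|S|\le K$, fix a vertex $a(S)$ that blocks $S$.

A \emph{down-set} is a family $\DD\subseteq2^{[N]}$, possibly empty, that is closed under taking subsets. For $A\subseteq[N]$, we use the down-sets
\[
\DD[A]=\{B:B\subseteq A\}\qquad\text{and}\qquad\DD(A)=\{B:B\subsetneq A\}.
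\]
A \emph{history} $\xi$ consists of a down-set $\DD$ and a tuple $\xi_A\in V^b$ for each $A\in\DD$. A \emph{fractional solution} $p$ assigns a distribution $p[\xi]$ on $V$ to every history $\xi$. The fractional solutions form a finite product of simplices.

We define a map $\Phi$ on fractional solutions. The idea is to hide a given history among many random ones, and then to block all of them at once.

A \emph{node} is a pair $(A,\omega)$ with $A\subseteq[N]$ and $\omega:\DD[A]\to[L]$. Its \emph{parents} are the nodes $(B,\omega|_{\DD[B]})$ for $B\subsetneq A$. There are at most $rL^r$ nodes. Given $p$ and a history $\xi$ on $\DD$, the \emph{experiment for $\xi$} gives each node a value $Y(A,\omega)\in V^b$, in order of increasing $|A|$, as follows.
\begin{itemize}
\item[--] If $A\in\DD$ and $\omega$ is identically $1$, then the node is \emph{planted}, and $Y(A,\omega)=\xi_A$.
\item[--] Otherwise, the values of its parents form a history $\xi'$ on $\DD(A)$, and $Y(A,\omega)$ consists of $b$ fresh independent samples from $p[\xi']$.
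\end{itemize}
Let $S$ be the set of vertices that occur in the values of the nodes. Then $|S|\le K$, and we define $\Phi(p)[\xi]$ to be the distribution of $a(S)$.

Each coordinate of $\Phi(p)$ is a polynomial in the coordinates of $p$. By Lemma~\ref{lem:brouwer}, there is a fractional solution with
\[
\Phi(p)=p .
\]
We fix such a $p$ for the rest of the section. Its main property is that a random extension of a history hardly changes the mean of any given function.

\begin{lemma}\label{lem:step}
Let $\xi$ be a history on $\DD$, and let $A\notin\DD$ satisfy $\DD(A)\subseteq\DD$. Let $\zeta$ consist of $b$ independent samples from $p[\xi|_{\DD(A)}]$, and let $(\xi,\zeta)$ be the history on $\DD\cup\{A\}$ that extends $\xi$ by $\zeta$. Then, for every fixed $g:V\to[-1,1]$, the random variable $p[\xi,\zeta](g)$ has mean $p[\xi](g)$ and variance at most $1/L$.
\end{lemma}
\begin{proof}
Run the experiment for $\xi$, and let $X=g(a(S))$. As $p$ is a fixed point, $\Ex X=p[\xi](g)$.

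For $\ell\in[L]$, let $\omega_\ell$ take the value $\ell$ at $A$ and the value $1$ on $\DD(A)$. Put $Y_\ell=Y(A,\omega_\ell)$. The nodes $(A,\omega_\ell)$ are not planted, but all their parents are. Hence $Y_1,\dots,Y_L$ are independent copies of $\zeta$, and we may draw them before all other random values. Conditioned on $Y_1$, the experiment for $\xi$ is exactly the experiment for $(\xi,Y_1)$. Using $\Phi(p)=p$ again, we get $\Ex[X\mid Y_1]=p[\xi,Y_1](g)$.

Fix $\ell$, and permute the nodes as follows. For a node $(C,\omega)$ with $A\subseteq C$, apply the transposition of $1$ and $\ell$ to the value $\omega(A)$. Leave all other nodes unchanged. This permutation maps the parent indexed by $B$ of any node to the parent indexed by $B$ of its image. It fixes the planted nodes, because no member of $\DD$ contains $A$. It therefore preserves the joint distribution of the values. It also leaves $S$ unchanged and exchanges $Y_1$ with $Y_\ell$. Thus
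\[
\Ex[X\mid Y_\ell]=p[\xi,Y_\ell](g)\qquad\text{for all }\ell\in[L].
\]
This gives the statement about the mean.

The variables $\Delta_\ell=\Ex[X\mid Y_\ell]-\Ex X$ are independent, with mean zero and a common variance $s^2$. Moreover, $\Ex[X\Delta_\ell]=s^2$. Since $|X|\le1$, the Cauchy--Schwarz inequality gives
\[
Ls^2=\Ex\Big[X\sum_{\ell=1}^L\Delta_\ell\Big]\le\sqrt{Ls^2},
\]
and so $s^2\le1/L$.
\end{proof}

\subsection{The Iterative Rounding algorithm}

We first record the property that rounding has to preserve. It depends only on the support.

\begin{lemma}\label{lem:support}
Every vertex in the support of $p[\xi]$ blocks the set of vertices occurring in $\xi$.
\end{lemma}
\begin{proof}
Since $p[\xi]=\Phi(p)[\xi]$, such a vertex equals $a(S)$ for a set $S$ that contains the entries of all planted nodes.
\end{proof}

Let $w(u,v)$ be $1$ if $u\to v$, be $0$ if $v\to u$, and be $1/2$ otherwise. Then $w$ is balanced. For distributions $x_1,\dots,x_h$ on $V$, define
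\[
\val(x_1,\dots,x_h)=\Ex\prod_{(i,j)\in E}w(u_i,u_j),\qquad\text{where the $u_j\sim x_j$ are independent.}
\]
For $j\in[h]$, let $I_j=\{j\}\cup\{i:i\prec j\}$. If $i\prec j$, then $I_i\subsetneq I_j$. If $(i,j)\in E$, then neither of $I_i$ and $I_j$ contains the other.

Algorithm~\ref{alg:round} rounds in two stages. It first replaces distributions given by $p$ with distributions whose values are multiples of $1/b$. It then selects $h$ of these and rounds them to single vertices. The second stage is always possible, because $\val$ is linear in each argument.

\begin{algorithm}[ht]
\SetAlgoNoLine
\KwIn{An ordered poset $P$ on $[h]$ and an oriented graph $D$ with $\gamma(D)>K(h)$.}
\KwOut{Vertices $v_1,\dots,v_h$ that form a weak copy of $P$ with positive probability.}
Take a fractional solution $p$ with $\Phi(p)=p$.

\For{$A\subseteq[N]$, in order of increasing size}{
Let $Z_A\in V^b$ consist of $b$ fresh independent samples from $p[Z|_{\DD(A)}]$.

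Let $\nu_A$ be the distribution of a uniformly random entry of $Z_A$.
}
Choose an $h$-cube $\psi$ maximizing $\val(\nu_{\psi(I_1)},\dots,\nu_{\psi(I_h)})$, and set $x_j:=\nu_{\psi(I_j)}$ for $j\in[h]$.

\For{$j=1,\dots,h$}{
Replace $x_j$ with the point mass at a vertex $v_j$ of its support, without decreasing $\val(x_1,\dots,x_h)$.
}
Output $v_1,\dots,v_h$.
\caption{Iterative Rounding for weak copies}
\label{alg:round}
\end{algorithm}

Consider the random history $Z$ drawn by the algorithm. For a down-set $\DD$, write $\mu_\DD=p[Z|_\DD]$, and write $\mu=p[Z]$ for the case $\DD=2^{[N]}$. For every history $\xi$ on $\DD$, we have
\begin{equation}\label{eq:product}
\Pr[Z|_\DD=\xi]=\prod_{A\in\DD}p[\xi|_{\DD(A)}]^{\otimes b}(\xi_A).
\end{equation}

\begin{lemma}\label{lem:conc}
Let $\DD$ be a down-set. Condition on $Z|_\DD$, and then fix any $g:V\to[-1,1]$.
\begin{enumerate}
\item If $\DD'\supseteq\DD$ is a down-set, then $\Ex\,|\mu_{\DD'}(g)-\mu_\DD(g)|\le\eta$.
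\item If $\DD(A)\supseteq\DD$, then $\Ex\,|\nu_A(g)-\mu_\DD(g)|\le2\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add the members of $\DD'\setminus\DD$ one at a time, in order of increasing size. This gives down-sets $\DD=\DD_0\subset\dots\subset\DD_m=\DD'$ with $m\le r$. By \eqref{eq:product} and Lemma~\ref{lem:step}, the sequence $\mu_{\DD_t}(g)$ is a martingale whose increments have variance at most $1/L$. Hence $\Ex(\mu_{\DD'}(g)-\mu_\DD(g))^2\le r/L=\eta^2$, which proves (1).

Given $Z|_{\DD(A)}$, the number $\nu_A(g)$ is an average of $b$ independent variables in $[-1,1]$ with mean $\mu_{\DD(A)}(g)$. So $\Ex\,|\nu_A(g)-\mu_{\DD(A)}(g)|\le b^{-1/2}=\eta$, and (2) follows from (1).
\end{proof}

\begin{theorem}\label{thm:weak}
For every ordered poset $P$ on $[h]$ and every oriented graph $D$ with $\gamma(D)>K(h)$, Algorithm~\ref{alg:round} outputs a weak copy of $P$ with positive probability. In particular, $D$ contains a weak copy of $P$.
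\end{theorem}
\begin{proof}
We start with condition (1) of Definition~\ref{def:weak}. The vertex $v_j$ is an entry of $Z_{\psi(I_j)}$, so it lies in the support of $p[Z|_{\DD(\psi(I_j))}]$. If $i\prec j$, then $\psi(I_i)\subsetneq\psi(I_j)$, so $v_i$ occurs in this history. Condition (1) follows from Lemma~\ref{lem:support}.

If the chosen cube has positive value, then $w(v_i,v_j)>0$ for all $(i,j)\in E$, which is condition (2). Hence it is enough to find a fixed $h$-cube $\psi$ with
\begin{equation}\label{eq:goal}
\Ex_Z\,\val(\nu_{\psi(I_1)},\dots,\nu_{\psi(I_h)})>0.
\end{equation}

For each $B\subseteq[N]$, apply Lemma~\ref{lem:reg} to $w$, $\mu_{\DD[B]}$ and $\varepsilon$. We obtain a partition $\Pi_B$ of $V$ with at most $M$ classes and a balanced function $W_B$. We make these choices by a fixed rule, so they are determined by $Z|_{\DD[B]}$. For an $h$-cube $\psi$, define
\[
G_\psi(u_1,\dots,u_h)=\prod_{(i,j)\in E}W_{\psi(I_i\cap I_j)}(u_i,u_j).
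\]
Let $t_\psi$ be the mean of $G_\psi$ when all the $u_j$ are drawn independently from the same distribution $\mu$. Thus $t_\psi$ is a function of $Z$.

\begin{claim}\label{cl:ramsey}
There is an $h$-cube $\psi$ with $\Ex_Z\,t_\psi\ge c$.
\end{claim}
\begin{proof}
Fix $Z$ and any $y_1,\dots,y_n\in V$. Since $W_B$ is balanced, for each $B\subseteq[N]$ we can choose a tournament $T_B$ on $[n]$ such that $W_B(y_k,y_l)\ge1/2$ for every arc $k\to l$ of $T_B$. There are at most $q$ tournaments on $[n]$. By Lemma~\ref{lem:cube}, there is an $h$-cube $\psi$ such that $T_{\psi(I)}$ is the same tournament for all $I\subseteq[h]$.

This tournament has $2^h$ vertices, so it has distinct vertices $k_1,\dots,k_h$ with $k_i\to k_j$ for all $i<j$. Indeed, we can repeatedly take a vertex of maximum out-degree and pass to its out-neighbourhood. Therefore $G_\psi(y_{k_1},\dots,y_{k_h})\ge2^{-h^2}$. So, for all $y_1,\dots,y_n$,
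\[
\sum_\psi\ \sum_{k_1,\dots,k_h\text{ distinct}}G_\psi(y_{k_1},\dots,y_{k_h})\ge2^{-h^2}.
\]
The inner sum has at most $n^h=2^{h^2}$ terms. Averaging over independent $y_1,\dots,y_n\sim\mu$ gives $\sum_\psi t_\psi\ge4^{-h^2}$. This holds for every $Z$, and there are at most $(h+2)^N$ cubes, so the claim follows.
\end{proof}

Fix this cube, which does not depend on $Z$, and put $A_j=\psi(I_j)$. For $(i,j)\in E$, the set $\psi(I_i\cap I_j)=A_i\cap A_j$ is a proper subset of both $A_i$ and $A_j$. Let $t'$ be the mean of $G_\psi$ when the $u_j\sim\nu_{A_j}$ are independent.

\begin{claim}\label{cl:types}
$\Ex_Z\,|t'-t_\psi|\le3hM^h\eta$.
\end{claim}
\begin{proof}
For $j\in[h]$, let $\Pi^j$ be the common refinement of the partitions $\Pi_{A_i\cap A_j}$, over all $i$ incomparable with $j$. It has at most $M^h$ classes and is determined by $Z|_{\DD(A_j)}$. The function $G_\psi$ takes values in $[0,1]$, and it depends on $u_j$ only through the class of $u_j$ in $\Pi^j$. Replacing $\mu$ with $\nu_{A_j}$ in one coordinate at a time, we get
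\[
|t'-t_\psi|\le\sum_{j=1}^h\sum_{U\in\Pi^j}|\nu_{A_j}(U)-\mu(U)|.
\]
For a given $j$, condition on $Z|_{\DD(A_j)}$, which fixes $\Pi^j$. Apply both parts of Lemma~\ref{lem:conc} with $\DD=\DD(A_j)$, with $\DD'=2^{[N]}$, and with $g$ the indicator of $U$. This shows that each term has conditional expectation at most $3\eta$.
\end{proof}

It remains to pass from the functions $W_B$ to the actual arcs.

\begin{claim}\label{cl:cut}
Let $(i,j)\in E$ and $B=A_i\cap A_j$. Then $\Ex_Z\,\|w-W_B\|_{\nu_{A_i},\nu_{A_j}}\le(\varepsilon+8\eta)^{1/4}$.
\end{claim}
\begin{proof}
Condition on $Z|_{\DD[B]}$ throughout. This fixes $F=w-W_B$ and $\lambda=\mu_{\DD[B]}$. Write $\sigma=\nu_{A_i}$ and $\tau=\nu_{A_j}$.

We have $\DD[A_i]\cap\DD[A_j]=\DD[B]$. Apply \eqref{eq:product} to the down-set $\DD[A_i]\cup\DD[A_j]$. Each factor involves only sets in $\DD[A_i]$ or only sets in $\DD[A_j]$. Hence $\sigma$ and $\tau$ are conditionally independent. Also, $\DD[B]$ is contained in both $\DD(A_i)$ and $\DD(A_j)$, so Lemma~\ref{lem:conc} gives
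\begin{equation}\label{eq:close}
\Ex\,|\sigma(g)-\lambda(g)|\le2\eta\qquad\text{and}\qquad\Ex\,|\tau(g)-\lambda(g)|\le2\eta
\end{equation}
for every fixed $g:V\to[-1,1]$.

Put $g_{v,v'}(u)=F(u,v)F(u,v')$. Then $\Box_{\sigma,\tau}(F)=\sum_{v,v'}\tau(v)\tau(v')\,\sigma(g_{v,v'})^2$, and so
\[
|\Box_{\sigma,\tau}(F)-\Box_{\lambda,\tau}(F)|\le2\sum_{v,v'}\tau(v)\tau(v')\,\big|\sigma(g_{v,v'})-\lambda(g_{v,v'})\big|.
\]
By independence and \eqref{eq:close}, the right side has expectation at most $4\eta$. The same argument in the second coordinate, with the functions $F(u,\cdot)F(u',\cdot)$, gives $\Ex\,|\Box_{\lambda,\tau}(F)-\Box_{\lambda,\lambda}(F)|\le4\eta$. Finally, $\Box_{\lambda,\lambda}(F)\le\|F\|_{\lambda,\lambda}\le\varepsilon$, by Lemma~\ref{lem:box} and the choice of $W_B$.

Thus $\Ex\,\Box_{\sigma,\tau}(F)\le\varepsilon+8\eta$. The claim follows from the lower bound in Lemma~\ref{lem:box} and Jensen's inequality.
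\end{proof}

Now replace the factors $W_{A_i\cap A_j}(u_i,u_j)$ of $G_\psi$ with $w(u_i,u_j)$, one at a time. This turns $t'$ into $\val(\nu_{A_1},\dots,\nu_{A_h})$. Consider the step for the pair $(i,j)$, and fix $Z$ and all $u_l$ with $l\ne i,j$. No other factor involves both $u_i$ and $u_j$, so the product of the other factors has the form $f(u_i)g(u_j)$ with $f,g:V\to[0,1]$. Hence this step changes the mean by at most $\|w-W_{A_i\cap A_j}\|_{\nu_{A_i},\nu_{A_j}}$.

Combining the three claims, and using $8hM^h\eta\le\varepsilon\le c$, we obtain
\[
\Ex_Z\,\val(\nu_{A_1},\dots,\nu_{A_h})\ \ge\ c-3hM^h\eta-h^2(\varepsilon+8\eta)^{1/4}\ \ge\ c-\frac{3c}{8}-\frac{2^{1/4}c}{4}\ >\ 0 .
\]
This proves \eqref{eq:goal}.
\end{proof}

In a tournament, a weak copy can fail to be a copy only by repeating a vertex. A small extension of the poset prevents this.

\begin{theorem}\label{thm:rebel}
Let $H$ be a poset tournament on $h$ vertices. Every tournament $T$ with $\gamma(T)>K(2h)$ contains a copy of $H$. In particular, every poset tournament is a rebel.
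\end{theorem}
\begin{proof}
Let $H=H(P)$. Extend $P$ to an ordered poset $P^+$ on $[2h]$ by placing the element $h+i$ above exactly the members of $I_i$, for each $i\in[h]$. By Theorem~\ref{thm:weak}, $T$ contains a weak copy $v_1,\dots,v_{2h}$ of $P^+$.

Let $i<j\le h$. Since $i\prec h+i$ and $T$ is a tournament, condition (1) gives $v_{h+i}\to v_i$. Since $j\notin I_i$, we have $(j,h+i)\in E(P^+)$, and condition (2) gives $v_{h+i}\not\to v_j$. Hence $v_i\ne v_j$.

So $v_1,\dots,v_h$ are distinct. The two conditions now determine all the arcs between them, and these are the arcs of $H(P)$.
\end{proof}

We remark that the directed triangle is a poset tournament, and that poset tournaments are closed under substituting one of them for a vertex of another. Hence all iterated substitutions of the directed triangle into itself are rebels. In particular, there are rebels of arbitrarily large chromatic number.

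\section{Small Witnesses for Large Domination Number}

We next turn to the question of \citet{hltw}. We need the following fact from \citet{cklst}, for which we include a proof.

\begin{lemma}\label{lem:large}
For every $k\ge1$, there is a poset tournament $H_k$ with $\gamma(H_k)>k$.
\end{lemma}
\begin{proof}
We build a poset in layers $V_1,\dots,V_{k+1}$. For each set $X\subseteq V_1\cup\dots\cup V_{t-1}$ with $|X|\le k$, including the empty set, the layer $V_t$ has $(k+1)^{k+1}$ new elements, which we call the \emph{covers} of $X$. The elements below a cover of $X$ are the members of $X$ and everything below them. By induction, at most $(k+1)^{t-1}$ elements are below or equal to a given element of $V_t$. Number the elements layer by layer, and let $H_k$ be the resulting poset tournament.

Let $|S|\le k$. Choose a layer $V_t$ disjoint from $S$, and let $X$ be the part of $S$ in the earlier layers. At most $k(k+1)^k$ elements lie below members of $S$, so some cover $v\in V_t$ of $X$ lies below none of them. Then $v$ has an arc to each member of $X$, because it is above that member. It also has an arc to each member of $S\setminus X$, because it is earlier than and incomparable with that member. Hence $v$ blocks $S$.
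\end{proof}

\begin{theorem}\label{thm:local}
For every $k\ge1$ there are $\ell$ and $K'$ such that every tournament $T$ with $\gamma(T)>K'$ contains
\begin{enumerate}
\item a subtournament on $\ell$ vertices with domination number greater than $k$, and
\item a subtournament on $\ell$ vertices whose reverse has domination number greater than $k$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\ell$ be the number of vertices of $H_k$, and let $K'=K(2\ell)$. Both $H_k$ and its reverse are poset tournaments, so $T$ contains both by Theorem~\ref{thm:rebel}.
\end{proof}

We note that every rebel is contained in $H_k$ for large $k$, and so it is a poset tournament. Together with Theorem~\ref{thm:rebel}, this shows that the rebels are exactly the poset tournaments.

\section{Bounded Domination in Oriented Graphs}

Finally, we allow non-adjacent pairs. A weak copy may now miss many arcs, and we recover them by a Ramsey argument. A \emph{copy} of one ordered poset in another is the image of an injection that preserves $<$, $\prec$ and incomparability.

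\begin{lemma}[\citealp{nr,ptw}]\label{lem:nr}
For all ordered posets $P_0,P_1$ and every $m\ge1$, there is an ordered poset $P_2$ with the following property. For every colouring of the copies of $P_0$ in $P_2$ with $m$ colours, there is a copy of $P_1$ in $P_2$ within which all copies of $P_0$ have the same colour.
\end{lemma}

\begin{theorem}\label{thm:oriented}
For every poset tournament $H$ and every integer $\alpha\ge1$, there is $K'$ such that every oriented graph $D$ with $\gamma(D)>K'$ contains $\alpha+1$ pairwise non-adjacent vertices or a copy of $H$.
\end{theorem}
\begin{proof}
Let $H=H(P)$. Let $P'$ consist of $P$, a chain of size $\alpha+1$ and an antichain of size $\alpha+1$, with no comparabilities between these three parts. Apply Lemma~\ref{lem:nr} twice, once for each ordered poset on two elements. We obtain an ordered poset $P''$ such that every colouring of its pairs with three colours admits a copy of $P'$ in which all comparable pairs have one colour and all incomparable pairs have one colour.

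Let $K'=K(|P''|)$. Suppose that $\gamma(D)>K'$ and that $D$ has no $\alpha+1$ pairwise non-adjacent vertices. By Theorem~\ref{thm:weak}, $D$ contains a weak copy $(v_i)$ of $P''$. Colour each pair $\{i,j\}$ according to whether $v_i$ and $v_j$ are equal, adjacent, or distinct and non-adjacent. Take a copy of $P'$ as above.

Its comparable pairs are not equal, by condition (1). They are not non-adjacent either, because $P'$ has a chain of size $\alpha+1$. Its incomparable pairs are not equal, since otherwise the image of an antichain element would equal the distinct images of two chain elements. They are not non-adjacent, because $P'$ has an antichain of size $\alpha+1$.

Hence all pairs are adjacent. Definition~\ref{def:weak} determines the directions of the arcs, and the image of $P$ is a copy of $H$.
\end{proof}

\begin{corollary}\label{cor:classes}
A hereditary class of oriented graphs has bounded domination number if and only if it omits some edgeless graph and some poset tournament.
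\end{corollary}
\begin{proof}
The condition is sufficient by Theorem~\ref{thm:oriented}. It is necessary because both the edgeless graphs and the tournaments $H_k$ have unbounded domination number.
\end{proof}

Taking $H=H_k$ and $\alpha=k$ also extends part (1) of Theorem~\ref{thm:local}. Every oriented graph of sufficiently large domination number has an induced subgraph of bounded size with domination number greater than $k$.

\section{Conclusions}

We have shown that poset tournaments are exactly the tournaments that a large domination number makes unavoidable. In oriented graphs, large independent sets are the only other obstruction to bounded domination. As a result, a sufficiently large domination number always has a witness of bounded size.

The proof treats the two kinds of constraints differently. The comparable pairs are handled by the support of a fractional fixed point, so rounding cannot damage them. The incomparable pairs are handled on average, and there the rounding errors can be made as small as we need.

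Our bound is a fourfold exponential, and we have not tried to optimize it. Its true order of growth remains open. It would also be interesting to apply fixed points indexed by histories to other problems in which every small set can be blocked, such as committee selection.

\begin{thebibliography}{99}

\bibitem[Aharoni and Holzman(1998)]{ah}
R.~Aharoni and R.~Holzman. Fractional kernels in digraphs. \emph{J. Combin. Theory Ser. B} 73, 1998.

\bibitem[Alon et~al.(2006)]{abkkw}
N.~Alon, G.~Brightwell, H.~A. Kierstead, A.~V. Kostochka, and P.~Winkler. Dominating sets in $k$-majority tournaments. \emph{J. Combin. Theory Ser. B} 96, 2006.

\bibitem[Bourneuf et~al.(2025)]{bct}
R.~Bourneuf, P.~Charbit, and S.~Thomass\'e. A dense neighborhood lemma: Applications of partial concept classes to domination and chromatic number. In \emph{FOCS}, 2025.

\bibitem[Bousquet et~al.(2019)]{blt}
N.~Bousquet, W.~Lochet, and S.~Thomass\'e. A proof of the Erd\H{o}s--Sands--Sauer--Woodrow conjecture. \emph{J. Combin. Theory Ser. B} 137, 2019.

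\bibitem[Charikar et~al.(2026)]{crw}
M.~Charikar, P.~Ramakrishnan, and K.~Wang. An exposition of five candidates suffice for a majority. arXiv:2606.14666, 2026.

\bibitem[Chudnovsky et~al.(2018)]{cklst}
M.~Chudnovsky, R.~Kim, C.-H. Liu, P.~Seymour, and S.~Thomass\'e. Domination in tournaments. \emph{J. Combin. Theory Ser. B} 130, 2018.

\bibitem[Colinot and Newman(2026)]{cn}
P.~Colinot and A.~Newman. Elections, fractional dichromatic number and domination in tournaments and digraphs. arXiv:2609.35186, 2026.

\bibitem[Cs\'aji(2025)]{csaji}
G.~Cs\'aji. Near-feasible solutions to complex stable matching problems. arXiv preprint, February 2025.

\bibitem[Frieze and Kannan(1999)]{fk}
A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.

\bibitem[Hales and Jewett(1963)]{hj}
A.~W. Hales and R.~I. Jewett. Regularity and positional games. \emph{Trans. Amer. Math. Soc.} 106, 1963.

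\bibitem[Harutyunyan et~al.(2019a)]{hlnt}
A.~Harutyunyan, T.-N. Le, A.~Newman, and S.~Thomass\'e. Coloring dense digraphs. \emph{Combinatorica} 39, 2019.

\bibitem[Harutyunyan et~al.(2019b)]{hltw}
A.~Harutyunyan, T.-N. Le, S.~Thomass\'e, and H.~Wu. Coloring tournaments: From local to global. \emph{J. Combin. Theory Ser. B} 138, 2019.

\bibitem[Ne\v{s}et\v{r}il and R\"odl(1984)]{nr}
J.~Ne\v{s}et\v{r}il and V.~R\"odl. Combinatorial partitions of finite posets and lattices---Ramsey lattices. \emph{Algebra Universalis} 19, 1984.

\bibitem[Nguyen et~al.(2025)]{nss}
Tung Nguyen, A.~Scott, and P.~Seymour. Some results and problems on tournament structure. \emph{J. Combin. Theory Ser. B} 173, 2025.

\bibitem[Nguyen and Vohra(2018)]{nv}
Th\`anh Nguyen and R.~Vohra. Near-feasible stable matchings with couples. \emph{Amer. Econ. Rev.} 108, 2018.

\bibitem[Paoli et~al.(1985)]{ptw}
M.~Paoli, W.~T. Trotter, and J.~W. Walker. Graphs and orders in Ramsey theory and in dimension theory. In \emph{Graphs and Order}, Reidel, 1985.

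\bibitem[Scarf(1967)]{scarf}
H.~E. Scarf. The core of an $N$ person game. \emph{Econometrica} 35, 1967.

\bibitem[Song et~al.(2025)]{snl}
H.~Song, Th\`anh Nguyen, and Y.-S. Lin. A few good choices. arXiv:2506.22133, 2025.

\end{thebibliography}

\end{document}
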